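\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{\bf L\'evy Flights with Pointwise Competition\\ below the Upper Critical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a population in $\R^d$ whose members disperse by L\'evy flights of index $\alpha$, reproduce and die quickly, and compete only with individuals at the same position. The formal macroscopic model is the fractional Fisher--KPP equation with branching noise, known in physics as the field theory of directed percolation with long-range infection. It is singular for $d\ge\alpha$, and the number of divergent orders in its perturbation series grows without bound as $d$ approaches $2\alpha$. We construct it in the whole range $d<2\alpha$. After a renormalization of the growth rate, lattice models converge in path space, without passing to subsequences, to a continuous self-dual measure-valued Markov process. The limits do not depend on the microscopic dispersal kernel, and they retain both the noise and the competition at full strength. The proof treats all orders at once and computes no counterterm.
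\end{abstract}

\section{Introduction}

The subject of this paper is the large-scale description of a population in which dispersal has long range and competition has short range. Spatial logistic models go back to Bolker and Pacala \cite{BP}. Fournier and M\'el\'eard \cite{FM} built them as measure-valued Markov processes, and Etheridge \cite{Et} studied their lattice and superprocess versions. Jourdain, M\'el\'eard and Woyczynski \cite{JMW} considered displacements attracted to a symmetric $\alpha$-stable law. When births and deaths occur at a rate comparable to the population size, they obtained a nonlinear superprocess with a fractional diffusion operator. Its death rate depends on $U*X$, where $U$ is a fixed bounded continuous kernel.

Replacing $U$ by a Dirac mass leads formally to
\begin{equation}\label{spde}
\partial_tX=-(-\Delta)^{\alpha/2}X+\theta X-gX^2+\sqrt{2gX}\,\dot W ,
\end{equation}
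where $\dot W$ is space-time white noise. For $\alpha=2$ this is the Langevin equation of directed percolation \cite{CS}. For $\alpha<2$ it was introduced by Janssen, Oerding, van Wijland and Hilhorst \cite{JOWH}, and studied by Hinrichsen and Howard \cite{HH}, as a model of epidemics carried by L\'evy flights. These authors find the upper critical dimension $2\alpha$ and use \eqref{spde} below it. But for $d\ge\alpha$ the stable superprocess has no density, and $X^2$ is meaningless. Power counting predicts a divergence of order $n$ in $g^2$ whenever $n(2\alpha-d)\le\alpha$. No argument of fixed order can therefore cover the range $d<2\alpha$.

The closest rigorous results are the following. For $d=1$ and $\alpha=2$ the solution is a function. Mueller and Tribe \cite{MT94,MT95} proved a phase transition and derived the equation from the contact process, and Horridge and Tribe \cite{HT} exploited its self-duality. Hutzenthaler and Wakolbinger \cite{HW} established the same duality on lattices. For $d\ge2$, Durrett and Perkins \cite{DP} treated a scaling in which competition survives only as a constant drift. Evans and Perkins \cite{EP} constructed pointwise competition between two different species, where no self-collisions occur. For $d>2\alpha$, Chen and Sakai \cite{ChS} proved mean-field behavior of spread-out long-range oriented percolation. We know of no published construction of \eqref{spde} with $d\ge\alpha$.

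We construct \eqref{spde} for every $d<2\alpha$. This means all $\alpha>1/2$ on the line, all $\alpha>1$ in the plane, and all $\alpha>3/2$ in dimension three. We also prove that the limit is unique and universal. For comparison, the fractional $\Phi^4_3$ measure was constructed in its full subcritical range by Duch, Gubinelli and Rinaldi \cite{DGR}, using flow equations. Our method is different and relies on positivity.

Our comparison of two models resembles the uniqueness argument of \cite{JMW}. There the backward equation of the limit has no smooth solution. One uses instead the backward solution of a \emph{regularized} model as a test function, and checks that the approximation error outweighs the loss of regularity. Here we use self-duality, testing one lattice model against the backward solution of another. The error over a time step $h$ must be $o(h)$, whereas the available bound is a small power of $h$. We show that the discrepancy between two models improves its own exponent until only one number is left, and that this number is a shift of the growth rate. The cut-off functions of \cite{JMW} also serve to prevent loss of mass at infinity.

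Several other ideas are borrowed. Our upper bounds are tree-graph inequalities in the sense of Aizenman and Newman \cite{AN}. Closing alternating bounds by a continuity argument follows Brydges, Fr\"ohlich and Sokal \cite{BFS}. Using an approximate multiplicativity of the two-point function in place of a lace expansion is in the spirit of Duminil-Copin and Panis \cite{DCP}, and the dyadic summation is that of Hyers \cite{Hy}. Our $L^2$ bounds on vertices resemble the Fock space estimates of Gubinelli and Perkowski \cite{GP}.

Section 2 describes the lattice model and its duality. Section 3 states the results. Section 4 contains the estimates for a single model. In Section 5 we compare two models and prove the theorems.

\section{Population process on the lattice}

Fix $d\ge1$, $\alpha\in(0,2]$ and $g>0$. The population lives on $\e\Z^d$, $0<\e\le1$.

\begin{itemize}
\item {\bf Assumption (H).} Individuals jump by $\e y$ at rate $\e^{-\alpha}J(y)$, where $J\ge0$ is even and summable on $\Z^d$. The function $\lambda(\xi)=\sum_yJ(y)(1-\cos\xi\cdot y)$ is positive on $[-\pi,\pi]^d\setminus\{0\}$, and $\lambda(\xi)\sim|\xi|^\alpha$ as $\xi\to0$.
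\end{itemize}

{\it Example 2.1.} For $\alpha<2$, take Pareto rates $J(y)=c|y|^{-d-\alpha}$, $y\ne0$, with the appropriate constant $c$.

{\it Example 2.2.} For $\alpha=2$, take $J(y)=\mathbf 1_{\{|y|=1\}}$.

\medskip
Let $A$ be the generator of this walk. For a growth rate $\beta\in\R$ and independent Brownian motions $B(x)$, the population density solves
\begin{equation}\label{sde}
dX_t(x)=\big(AX_t(x)+\beta X_t(x)-gX_t(x)^2\big)dt+\sqrt{2g\e^{-d}X_t(x)}\,dB_t(x).
\end{equation}
This is the diffusion approximation of a birth and death process with fast turnover and competition within each site \cite{Et,HW}. Giving competition and noise the same coefficient only fixes the unit of mass.

We identify a lattice function with the function on $\R^d$ that is constant on the cells $x+[-\e/2,\e/2)^d$. We write $\pi$ for averaging over cells, $\delta_x$ for $\e^{-d}$ times the indicator of the cell of $x$, and $\la f,f'\ra=\int ff'$. Let $p_t=e^{tA}\delta_0$, and let $p^0_t$ be the stable density with Fourier transform $e^{-t|\xi|^\alpha}$. An even kernel also denotes convolution by that kernel; for lattice kernels this is preceded by $\pi$.

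By \cite[Proposition 2.1 and Lemma 3.3]{HW}, equation \eqref{sde} has a unique strong solution, dominated by the solution without the term $-gX^2$. For $\mu\in L^1_+$, let $\E^\mu$ refer to $X_0=\pi\mu$. The total mass is then dominated by a Feller diffusion, and it has moments of all orders. Since $\|X_t\|_\infty\le\e^{-d}\|X_t\|_1$, this justifies the uses of It\^o's formula below. Put
$$H_t(\mu,\nu)=\E^\mu e^{-\la X_t,\nu\ra},\qquad m_t^\mu=\E^\mu X_t,\qquad w_t^{\mu,\nu}(z)=\E^\nu\big[X_t(z)e^{-\la\mu,X_t\ra}\big].$$

For lattice functions $\mu,\nu$, the generator maps $\mu\mapsto e^{-\la\mu,\nu\ra}$ to
$$e^{-\la\mu,\nu\ra}\big(-\la A\mu,\nu\ra-\beta\la\mu,\nu\ra+g\la\mu^2,\nu\ra+g\la\mu,\nu^2\ra\big),$$
which is symmetric in $\mu$ and $\nu$. Differentiating $s\mapsto\E e^{-\la X_s,Y_{t-s}\ra}$, for independent solutions started from $\mu$ and $\nu$, gives the self-duality of \cite[Theorem 3]{HW}:
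\begin{equation}\label{dual}
H_t(\mu,\nu)=H_t(\nu,\mu).
\end{equation}
If $X$ has growth rate $\beta+\sigma$ instead, and a prime refers to that model, the same computation gives
\begin{equation}\label{shift0}
H_t(\mu,\nu)-H'_t(\mu,\nu)=\sigma\int_0^t\E\big[\la X_s,Y_{t-s}\ra e^{-\la X_s,Y_{t-s}\ra}\big]ds .
\end{equation}
Finally, take $\sigma=0$ and replace $Y$ by a sum $Y^1+Y^2$ of independent solutions. The only term that does not cancel is $2g\la X,Y^1Y^2\ra$. By the Markov property, the continuous martingales $H_{t-s}(X_s,\nu_i)$, $i=1,2$, therefore have bracket
\begin{equation}\label{bracket}
2g\int_0^s\big\la X_r,\,w_{t-r}^{X_r,\nu_1}\,w_{t-r}^{X_r,\nu_2}\big\ra\,dr .
\end{equation}

\section{Scaling limits of the population process}

Let $M_F$ be the space of finite measures on $\R^d$ with the weak topology.

\begin{thm}\label{main}
Assume {\rm(H)} and $d<2\alpha$. There are numbers $\beta^*_\e$ with the following properties.

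(i) Suppose that $\beta_\e-\beta^*_\e\to\theta\in\R$ as $\e\to0$, and let $0\le u\in L^1\cap L^2$. The solution of \eqref{sde} with $\beta=\beta_\e$ and $X_0=\pi u$ converges in law in $C([0,\infty),M_F)$. Its limit $P^u_\theta$ is the law of a time-homogeneous Markov process.

(ii) The families $(P^u_\theta)_u$ are distinct for distinct $\theta$. Any other $J$ satisfying {\rm(H)} gives the same families, up to adding a constant to $\theta$.

(iii) If $d>\alpha$, then $\beta^*_\e$ lies between two positive multiples of $\e^{\alpha-d}$ for small $\e$.
\end{thm}

The next theorem identifies the noise and the competition in the limit.

\begin{thm}\label{props}
Fix $\theta$, and let $\E^u$ refer to $P^u_\theta$. For nonnegative $u,v\in C_c(\R^d)$,
$$\E^ue^{-\la X_t,v\ra}=\E^ve^{-\la X_t,u\ra},$$
and, as $h\downarrow0$,
\begin{align}
{\rm Var}^u\la X_h,v\ra&=2gh\,\la u,v^2\ra+o(h),\label{noise}\\
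2\,\E^u\la X_h,v\ra-\E^{2u}\la X_h,v\ra&=2gh\,\la u^2,v\ra+o(h).\label{comp}
\end{align}
\end{thm}

\noindent{\it Remark 3.1.} Formulas \eqref{noise} and \eqref{comp} are those predicted by \eqref{spde}; the combination in \eqref{comp} removes all terms that are linear in $u$. In particular the limit is random and does not have the branching property.

\medskip
\noindent{\it Remark 3.2.} The number $\beta^*_\e$ is defined by a condition of demographic balance: the expected mass of an infinitesimal population returns to its initial value at a fixed small time $t_0$. Formally, $\beta^*_\e$ contains a term of size $\e^{n(2\alpha-d)-\alpha}$ for each $n<\alpha/(2\alpha-d)$, and a logarithm in the case of equality. We do not use this expansion.

\section{Auxiliary Lemmas}

Fix $\gamma\in(0,1/2)$ with $\gamma\le1-d/(2\alpha)$, taking equality if $d>\alpha$. Put $\kappa=1-3\gamma/2$. Constants are independent of $\e$ unless written $C_\e$.

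\subsection*{Moment kernels}

A kernel with $n$ leaves is a function $S(y;x_1,\dots,x_n)$ that is symmetric in the $x_i$. It acts on functions of $n$ variables by integration over the leaves. The kernels of interest are
$$T^n_t(y;\cdot)=\lim_{a\downarrow0}a^{-1}\,\E^{a\delta_y}X_t^{\otimes n}.$$
We write $T^1_t(y;x)=\tau_t(x-y)$, where $\tau_t$ is even, and
$$\chi_t=\|\tau_t\|_1,\qquad \Gamma_{s,r}=\tau_s*\tau_r-\tau_{s+r}.$$

Let $k=(k_1,\dots,k_n)$ have positive integer entries. Put $|k|=\sum k_l$, and call $o(k)=|k|-n$ its order. Let $T^k_t=T^{k_1}_t\otimes\dots\otimes T^{k_n}_t$. Given $i<j$ and kernels $S_l$ with $k_l$ leaves, the \emph{vertex operator} acts on functions of $|k|-1$ variables by
$$VF(x_1,\dots,x_n)=\int\prod_{l=1}^nS_l(x_l;\mathbf w_l)\,F(\mathbf w)\,d\mathbf w .$$
The blocks $\mathbf w_l$ are disjoint, except that $\mathbf w_i$ and $\mathbf w_j$ share their first variable. We write $V_t^{ijk}$ when $S_l=T^{k_l}_t$.

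\begin{lem}\label{exp}
The limits $T^n_t$ exist. Let $M^n_t=\E^\mu X_t^{\otimes n}$. For each $K\ge0$, with coefficients that depend only on $g$ and the indices,
\begin{align}
\Big|(m^\mu_t)^{\otimes n}-\sum_{o(k)<K}c_kT^k_t\mu^{\otimes|k|}\Big|&\le C\sum_{o(k)=K}T^k_t\mu^{\otimes|k|},\label{e1}\\
\Big|M^n_t-(m^\mu_t)^{\otimes n}-\sum_{\substack{i<j\\o(k)<K}}c_{ijk}\int_0^tV^{ijk}_{t-s}M_s^{|k|-1}ds\Big|&\le C\sum_{\substack{i<j\\o(k)=K}}\int_0^tV^{ijk}_{t-s}M_s^{|k|-1}ds.\label{e2}
\end{align}
In order zero, $c_k=1$ and $c_{ijk}=2g$. For $n\ge2$, \eqref{e2} also holds with each $M^l$ replaced by $T^l(y;\cdot)$ and the term $(m^\mu_t)^{\otimes n}$ deleted. Moreover $\Gamma_{s,r}\ge0$, and for $K\ge1$,
\begin{equation}\label{e3}
\Big|\Gamma_{s,r}(x-y)-\sum_{l=2}^K\frac{(-1)^l}{l!}\la T^l_s(y;\cdot),T^l_r(x;\cdot)\ra\Big|\le\la T^{K+1}_s(y;\cdot),T^{K+1}_r(x;\cdot)\ra .
\end{equation}
If a prime refers to the growth rate $\beta+\sigma$ with $\sigma\ge0$, then $\tau'_t\ge\tau_t$ and
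\begin{equation}\label{e4}
0\le\Big(\sigma\int_0^t\tau'_s*\tau_{t-s}\,ds-\tau'_t+\tau_t\Big)(x)\le\sigma\int_0^t\la (T')^2_s(0;\cdot),T^2_{t-s}(x;\cdot)\ra\,ds .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{dual},
\begin{equation}\label{mdual}
\la m^\mu_t,\nu\ra=\lim_{a\downarrow0}a^{-1}\E^{a\nu}\big(1-e^{-\la\mu,X_t\ra}\big).
\end{equation}
The moments of the system without competition, started from $a\delta_y$, are polynomials in $a$ with nonnegative coefficients and no constant term. Their values at $a=1$ therefore dominate $a^{-1}\E^{a\delta_y}X_t^{\otimes n}$ for $a\le1$. This justifies all the limits $a\downarrow0$ below.

Take $\nu=\delta_y$ and $\mu=\sum s_i\mu_i$ in \eqref{mdual}. The resulting functions of $(s_i)\ge0$ converge pointwise, and their derivatives of each order are uniformly bounded. Hence all derivatives converge. This gives the existence of $T^n_t$ and of $D^\mu_t(y,z)=\lim a^{-1}w_t^{\mu,a\delta_y}(z)$. Taylor's formula for the exponential yields
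\begin{equation}\label{taylor}
\begin{aligned}
m^\mu_t(y)&\simeq\sum_{l\ge1}\frac{(-1)^{l-1}}{l!}\la T^l_t(y;\cdot),\mu^{\otimes l}\ra,\\
D^\mu_t(y,z)&\simeq\sum_{l\ge1}\frac{(-1)^{l-1}}{(l-1)!}\la T^l_t(y;z,\cdot),\mu^{\otimes(l-1)}\ra .
\end{aligned}
\end{equation}
Here $\simeq$ means that the error after any number of terms, including none, lies between zero and the first omitted term. To obtain \eqref{e1}, expand the $n$ factors one after another, stopping whenever the accumulated order reaches $K$, and bound the factors not yet expanded by their first terms.

Take $\nu_i=a\delta_{x_i}$ in \eqref{bracket}, divide by $a^2$ and let $a\downarrow0$. The martingales $m^{X_s}_{t-s}(x_i)$, which end at $X_t(x_i)$, have brackets
\begin{equation}\label{bracket2}
2g\int_0^s\big\la X_r,D^{X_r}_{t-r}(x_i,\cdot)D^{X_r}_{t-r}(x_j,\cdot)\big\ra\,dr .
\end{equation}
It\^o's formula for their product shows that $M^n_t(x_1,\dots,x_n)-\prod_lm_t^\mu(x_l)$ equals
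$$2g\sum_{i<j}\int_0^t\E^\mu\Big[\big\la X_s,D^{X_s}_{t-s}(x_i,\cdot)D^{X_s}_{t-s}(x_j,\cdot)\big\ra\prod_{l\ne i,j}m^{X_s}_{t-s}(x_l)\Big]ds .$$
Expanding as before proves \eqref{e2}. For the version with $T$, take $\mu=a\delta_y$ and divide by $a$; the product of means is $O(a^n)$.

The Markov property gives $\tau_{s+r}(x-y)=\lim a^{-1}\E^{a\delta_y}m^{X_s}_r(x)$. Inserting \eqref{taylor} proves \eqref{e3} and $\Gamma\ge0$. For the last assertions, take $\mu=a\delta_0$ and $\nu=b\delta_x$ in \eqref{shift0}, use $z-z^2\le ze^{-z}\le z$, divide by $ab$, and let $b\downarrow0$ and then $a\downarrow0$.
\end{proof}

The equation for the mean gives
$$\tau_t=e^{\beta t}p_t-g\int_0^te^{\beta(t-s)}p_{t-s}*\big(x\mapsto T^2_s(0;x,x)\big)ds .$$
Together with \eqref{e2} for $K=0$, this shows that $t\mapsto\tau_t$ is continuous in $L^1$ and that
\begin{equation}\label{crude}
\tau_t\le e^{\beta t}p_t,\qquad\|e^{\beta t}p_t-\tau_t\|_1\le C_\e t^2e^{2|\beta|t}.
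\end{equation}

\subsection*{Profiles}

The \emph{profile} of a kernel is
$$\bar S(x)=\sup_y\|S(y;y+x,\cdot)\|_2 ,$$
where the norm is taken in the remaining leaves. We measure functions and kernels at time scale $t$ by
$$[f]_t=\int|f|\,\omega_t+t^{1-\gamma}\|f\|_2,\qquad\omega_t(x)=1+(|x|^\alpha/t)^\kappa,\qquad[S]_t=[\bar S]_t .$$
In this section $x$ and $y$ run over the lattice, and integrals are sums with weight $\e^d$. The norms $[\cdot]_t$ and $[\cdot]_{2t}$ are equivalent, and Young's inequality gives
\begin{equation}\label{conv}
[f*f']_{s+r}\le C[f]_s[f']_r .
\end{equation}

\begin{lem}\label{vertex}
A kernel $S$ has norm at most $\|\bar S\|_1$ as an operator between $L^2$ spaces, and
$$[\la S(y;\cdot),S'(x;\cdot)\ra]_{s+r}\le C[S]_s[S']_r .$$
For a vertex operator and symmetric $F$,
\begin{equation}\label{v1}
\|VF(x,\cdot)\|_2\le\|\bar S_j\|_2\prod_{l\ne1,j}\|\bar S_l\|_1\int\bar S_1(w-x)\,\|F(w,\cdot)\|_2\,dw .
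\end{equation}
Consequently $\|V\|\le r^{\gamma-1}\prod_l[S_l]_r$ on $L^2$. For any kernel $S$, the kernel $y\mapsto V(S(y;\cdot))$ satisfies
\begin{equation}\label{v2}
[VS]_{s+r}\le Cr^{\gamma-1}[S]_s\prod_l[S_l]_r .
\end{equation}
\end{lem}

\begin{proof}
The Cauchy--Schwarz inequality in all leaves but the first gives
$$|SF(y)|\le\int\bar S(w-y)\|F(w,\cdot)\|_2\,dw .$$
The first two assertions follow from Young's inequality and \eqref{conv}.

For \eqref{v1}, let $w$ be the first variable of $\mathbf w_1$ and let $z$ be the shared variable; they coincide if $i=1$. Keep $w$ fixed. First integrate out the variables of $\mathbf w_j$ other than $z$. For fixed $z$ this is an operator with Hilbert--Schmidt norm at most $\|\bar S_j\|_2$. Next apply the operators $S_l$, $l\ne1,j$, which do not involve $w$. Finally apply $S_1$ and use the last display. The bound on $\|V\|$ and \eqref{v2} follow from Young's inequality and \eqref{conv}.
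\end{proof}

\subsection*{The two-point function}

\begin{lem}\label{heat}
For $t\le1$ and $0<b<\alpha$, we have $[p_t]_t\le C$ and $\int p_t|x|^b\le C_bt^{b/\alpha}$. If $f$ is even, $\int f=0$, and $t/2\le r\le t$, then
\begin{equation}\label{gain}
[p_r*f]_t\le C\int|f(y)|\,(|y|^\alpha/t)^\kappa\,dy .
\end{equation}
The same holds for $p^0$ on $\R^d$. For fixed $t$, the function
$$e_\e(x)=\sup_{|z|\le2\sqrt d\,\e}|p_t(x+z)-p^0_t(x)|$$
satisfies $[e_\e]_t\to0$, the norm being taken on $\R^d$.
\end{lem}

\begin{proof}
The symbol $\lambda_\e(\xi)=\e^{-\alpha}\lambda(\e\xi)$ is at most $C|\xi|^\alpha$ on $\R^d$, and at least $c|\xi|^\alpha$ on $[-\pi/\e,\pi/\e]^d$. Plancherel's formula gives $\|p_t\|_2\le Ct^{-d/2\alpha}\le Ct^{\gamma-1}$. The moment bound follows from
$$\int p_t|x|^b=c_b\int(1-e^{-t\lambda_\e(\xi)})|\xi|^{-d-b}d\xi .$$
Fourier inversion shows that $e_\e\to0$ uniformly. The moment bound with $b>\alpha\kappa$ then gives $[e_\e]_t\to0$.

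Let $\nabla^2_yf=f(\cdot+y)+f(\cdot-y)-2f$. Since $p_r*f=\frac12\int f(y)\nabla_y^2p_r\,dy$, it suffices to prove
$$[\nabla^2_yp_t]_t\le C\zeta^{\alpha\kappa},\qquad\zeta=|y|/R,\quad R=t^{1/\alpha}.$$
This is clear for $\zeta\ge1$. Let $0<\zeta<1$, so that $\e<R$. Write $p_t=p'*p''$, where $p'$ contains the jumps of size at most $R$ and $p''$ the others. Averaging $\lambda_\e$ over $|\xi|\le1/R$ shows that the jump measure $\mathcal J$ satisfies $t\int(1\wedge|x|^2/R^2)\,d\mathcal J\le C$. Hence $\widehat{p'}\le Ce^{-t\lambda_\e}$, and $\int p'|x/R|^n\le C_n$ for all $n$. The Fourier formula above also gives $\int p''\omega_t\le C$.

By Plancherel's formula, $\|\nabla_y^2p'\|_2\le C\zeta^2R^{-d/2}$. Splitting space at radius $LR$, with $L\ge2$, yields
$$\int|\nabla^2_yp'|\,\omega_t\le C\zeta^2L^{d/2+2}+C_nL^{-n}.$$
Since $\alpha\kappa<2$, we may take $L=2\zeta^{-c}$ with $c$ small, and then $n$ large. Convolving with $p''$ proves the claim. Fatou's lemma transfers it to $p^0$.
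\end{proof}

The next lemma says that the shape of $\tau_t$ is controlled for as long as its mass is. Put
$$q_t=\tau_t/\chi_t,\qquad\Delta_t=q_t-p_t,\qquad\Sigma_t=\Delta_{2t}-2p_t*\Delta_t .$$
Since $\chi_{2t}=\chi_t^2-\|\Gamma_{t,t}\|_1$, we have
\begin{equation}\label{Sigma}
\Sigma_t=\frac{\|\Gamma_{t,t}\|_1\,q_t*q_t-\Gamma_{t,t}}{\chi_{2t}}+\Delta_t*\Delta_t .
\end{equation}
This function is even and has integral zero.

\begin{lem}\label{apriori}
There are $t_0\in(0,1]$ and $C$, independent of $\e$ and $\beta$, with the following property. If $t_1\le t_0$ and $\chi\le2$ on $[0,t_1]$, then for $t=s+r\le t_1$ we have $\chi_t>0$ and
\begin{equation}\label{ap}
[\Delta_t]_t+[\Sigma_{t/2}]_t\le Ct^{2\gamma},\quad[T^2_t]_t\le Ct^\gamma\chi_t,\quad[\Gamma_{s,r}]_t\le Ct^{2\gamma}\chi_s\chi_r .
\end{equation}
Moreover, with $s_n=2^{-n}t$,
\begin{equation}\label{series}
\Delta_t=\sum_{n\ge1}2^{n-1}p_{t-2s_n}*\Sigma_{s_n},
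\end{equation}
and the $n$th term has $[\cdot]_t$ norm at most $C2^{-n\gamma/2}t^{2\gamma}$.
\end{lem}

\begin{proof}
Consider the conditions
\begin{equation}\label{boot}
\chi_t>0,\qquad[\Delta_t]_t\le t^\gamma,\qquad\chi_s\chi_r\le2\chi_t\quad(s+r=t).
\end{equation}
For fixed $\e$ and $\beta$ they hold for small $t$. Indeed, \eqref{crude} gives $\|\Delta_t\|_1=O(t^2)$. Since $p_t$ is a compound Poisson law, $\int(p_t+q_t)|x|^{\alpha\kappa}=O(t)$. Thus $[\Delta_t]_t=O(t^{1-\kappa})$, and $1-\kappa>\gamma$. All quantities in \eqref{boot} are continuous in time, by \eqref{crude} and dominated convergence.

Suppose that \eqref{boot} holds up to some time $t^*\le t_1$, and let $t\le t^*$. Then $[\tau_t]_t\le C\chi_t$. By \eqref{e2} with $K=0$ and \eqref{v2},
$$[T^2_t]_t\le C\int_0^t(t-s)^{\gamma-1}\chi_s\chi_{t-s}^2\,ds\le Ct^\gamma\chi_t .$$
The bound on $\Gamma$ follows from \eqref{e3} with $K=1$. Then \eqref{Sigma} gives $[\Sigma_s]_s\le Cs^{2\gamma}$ for $2s\le t^*$.

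Iterating $\Delta_{2s}=2p_s*\Delta_s+\Sigma_s$ gives the first $N$ terms of \eqref{series}, with remainder $2^Np_{t-s_N}*\Delta_{s_N}$. The remainder tends to zero in $L^1$ by \eqref{crude}. By \eqref{gain}, the $n$th term has norm at most
$$C2^{n(1-\kappa)}s_n^{2\gamma}=C2^{-n\gamma/2}t^{2\gamma};$$
for $n=1$ no smoothing is needed. Hence $[\Delta_t]_t\le Ct^{2\gamma}$. Also $\chi_t\ge(1-Ct^{2\gamma})\chi_s\chi_r$. If $t_0$ is small, these are strict improvements of \eqref{boot}. By continuity, \eqref{boot} holds up to $t_1$.
\end{proof}

Call a family of models \emph{tuned} if $|\chi_t-1|\le Ct^{2\gamma}$ on some interval $[0,t_1]$, uniformly over the family. Lemma \ref{apriori} then applies for small $t$. Since $\tau_{s+r}\le\tau_s*\tau_r$, the norms $[\tau_t]_t$ are bounded on bounded time intervals. Induction on $n$, using \eqref{e2} with $K=0$ and \eqref{v2}, gives on such intervals
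\begin{equation}\label{tuned}
[\tau_t-p_t]_t\le Ct^{2\gamma},\qquad[T^n_t]_t\le C_nt^{(n-1)\gamma},\qquad\|V^{ijk}_t\|\le C_kt^{\gamma-1+o(k)\gamma}.
\end{equation}

\begin{lem}\label{tuning}
(i) Adding bounded numbers $\sigma$ to the growth rates of a tuned family gives a tuned family, and for small $t$,
\begin{equation}\label{shift}
|\log\chi'_t-\log\chi_t-\sigma t|\le Ct^{1+2\gamma}.
\end{equation}
(ii) After decreasing $t_0$, there are growth rates $\beta^*_\e$ that form a tuned family and give $\chi_{t_0}=1$. For $\sigma>0$, the growth rate $\beta^*_\e-\sigma$ gives $\chi_{t_0}\le1-(\sigma\wedge1)t_0/16$.
\end{lem}

\begin{proof}
(i) By \eqref{e4}, $|\chi'_t-\chi_t|\le|\sigma|\int_0^t\chi'_s\chi_{t-s}\,ds$. Gronwall's lemma shows that the new family is tuned. Integrating \eqref{e4} in $x$ and using \eqref{tuned} gives \eqref{shift}.

(ii) Fix $\e$. By \eqref{e4} and \eqref{crude}, $\chi_t$ is nondecreasing and continuous in $\beta$, uniformly for $t\le t_0$. At $\beta=0$ we have $\chi\le1$, while $\chi_{1/\beta}\to e$ as $\beta\to\infty$. Choose $\bar\beta$ for which $\max_{[0,t_0]}\chi=2$, the maximum being attained at $t^*$. Put $f=\log\chi$. For $0\le\beta\le\bar\beta$ and $s+r\le t_0$, Lemma \ref{apriori} gives, when $t_0$ is small,
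\begin{equation}\label{additive}
0\le f(s)+f(r)-f(s+r)\le C(s+r)^{2\gamma}\le\tfrac12\log2 .
\end{equation}
Take $\beta=\bar\beta$. Then $2t^*>t_0$, since otherwise $f(2t^*)>\log2$. For $r\le t^*$ we have $f(r)\ge f(t^*)-f(t^*-r)\ge0$. Applying \eqref{additive} to $t^*$ and $t_0-t^*$ gives $f(t_0)>0$. Hence some $\beta^*_\e\in[0,\bar\beta]$ gives $\chi_{t_0}=1$.

For this growth rate, $\chi\le2$ on $[0,t_0]$, and $\chi_t\ge1/\chi_{t_0-t}\ge1/2$. Choose $n$ with $2^nt\in(t_0/2,t_0]$. Since $2\gamma<1$, \eqref{additive} gives
$$|f(t)|\le2^{-n}\log2+C\sum_{l<n}2^{-l}(2^lt)^{2\gamma}\le Ct^{2\gamma}.$$
Thus the family is tuned.

For the last assertion we may assume $\sigma\le1$. With growth rate $\beta^*_\e-\sigma$, we have $2\ge\chi_t\ge1/2-4t_0\ge1/4$ on $[0,t_0]$. Lemma \ref{apriori} applies to both models, and \eqref{e4} gives $1-\chi_{t_0}\ge\sigma t_0(1/8-Ct_0^{2\gamma})$. Here $C$ does not change when $t_0$ is decreased.
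\end{proof}

\subsection*{Random initial conditions}

Call a family of random elements $\mu$ of $L^1_+\cap L^2$ \emph{regular} if $\|\E\mu^{\otimes n}\|_2$ is bounded over the family for each $n$. Let $\mu,\nu$ be independent and regular, and let $U$ be an integral operator whose absolute kernel is bounded on $L^2$. For even $N$,
\begin{equation}\label{poly}
\E\la U\mu^{\otimes j},\nu^{\otimes l}\ra^N=\la U^{\otimes N}\E\mu^{\otimes jN},\E\nu^{\otimes lN}\ra\le C\|U\|^N .
\end{equation}

\begin{lem}\label{regular}
Consider a tuned family on a bounded time interval, with $X$ started from a regular $\mu$.

(i) The random functions $X_t$ form a regular family. If $\mu=u$ is deterministic, then $\E\la X_t,1\ra^n$ and $\int\|\E[X_t(x)X_t^{\otimes n}]\|_2\,dx$ are also bounded.

(ii) If $\nu$ is regular and independent of $(\mu,X)$, then for small $h$ and every $N$,
\begin{equation}\label{small}
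\limsup_{\e\to0}\big\|\la X_h,\nu\ra-\la p^0_h\mu,\nu\ra\big\|_{L^N}\le C_Nh^{\gamma/2}.
\end{equation}
\end{lem}

\begin{proof}
(i) Use \eqref{e2} with $K=0$, the bound $m^\mu_t\le\tau_t\mu$, and induction on $n$. Take the $L^2$ norm for the first assertion, integrate over all variables for the second, and use \eqref{v1} for the third. The singularity $(t-s)^{\gamma-1}$ is integrable.

(ii) Condition on $\nu$. By \eqref{bracket2}, $\la X_h-m^\mu_h,\nu\ra$ is the final value of a continuous martingale whose bracket is at most
$$2g\int_0^h\la X_s,(\tau_{h-s}\nu)^2\ra\,ds .$$
The integrand is $\la V_{h-s}X_s,\nu^{\otimes2}\ra$, with a vertex of order zero. By \eqref{poly} and \eqref{tuned}, every $L^N$ norm of the bracket is at most $C_Nh^\gamma$. The Burkholder--Davis--Gundy inequality gives a contribution $C_Nh^{\gamma/2}$. Next, $0\le\tau_h\mu-m^\mu_h\le T^2_h\mu^{\otimes2}$, which contributes $C_Nh^\gamma$ by \eqref{poly}. Finally $\|\tau_h-p^0_h\|\le Ch^{2\gamma}+o(1)$ in operator norm, by \eqref{tuned} and Lemma \ref{heat}.
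\end{proof}

\section{Proofs of the Theorems}

\paragraph{Proof of Theorem \ref{main}}
There are six steps. In the first three we consider two tuned sequences of models, with meshes $\e,\tilde\e\to0$ and possibly different jump rates. A tilde refers to the second sequence.

\medskip
\noindent{\bf Step 1.} \emph{The kernels of the two models differ by a shift of the growth rate.}

Regard all kernels as piecewise constant functions of variables in $\R^d$. Define profiles with $x,y\in\R^d$, and replace $t$ by $t+(\e\vee\tilde\e)^\alpha$ in the weight $\omega_t$. Inequality \eqref{conv} and Lemma \ref{vertex} remain valid with the same proofs. The new profile of a lattice kernel is at most a sum of $3^d$ translates of the old one, by vectors of length $O(\e)$. Hence all the bounds of Section 4 persist.

In this step, $F_t=O(t^b)$ means that $\limsup[F_t]_t\le Ct^b$ for all small $t$, the upper limit being taken along the sequences. For numbers we use the absolute value. The uniform bounds \eqref{tuned} allow upper limits to be taken inside time integrals. Lemma \ref{heat} gives $\limsup[p_t-\tilde p_t]_t=0$. Consider the property
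\begin{equation}\tag{$P_b$}
T^n_t-\tilde T^n_t=O(t^b)\qquad\text{for all }n\ge1 .
\end{equation}
Property $(P_0)$ holds. Assume $(P_b)$ for some $b\in[0,1]$.

Apply \eqref{e2} to both models, with $K$ so large that the remainders are $O(t^2)$. The difference of two corresponding terms is a sum of terms in which one kernel is replaced by a difference. By \eqref{v2}, each of these is $O\big(t^b\int_0^t(t-s)^{\gamma-1}ds\big)$. Thus
\begin{equation}\label{c1}
T^n_t-\tilde T^n_t=O(t^{b+\gamma}),\qquad n\ge2 .
\end{equation}
Apply \eqref{e3} in the same way. Each term now contains one difference \eqref{c1} and one factor $O(t^\gamma)$, so
$$\Gamma_{t,t}-\tilde\Gamma_{t,t}=O(t^{b+2\gamma}).$$
Put $\varphi_t=\log\chi_t-\log\tilde\chi_t$. By $(P_b)$, the differences of $\chi$, $q$ and $\Delta$ between the two models are $O(t^b)$, while $\Gamma_{t,t}$ and $\Delta_t$ are $O(t^{2\gamma})$. The identity $\chi_{2t}=\chi_t^2-\|\Gamma_{t,t}\|_1$ and \eqref{Sigma} therefore give
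\begin{equation}\label{c2}
\varphi_{2t}-2\varphi_t=O(t^{b+2\gamma}),\qquad\Sigma_t-\tilde\Sigma_t=O(t^{b+2\gamma}).
\end{equation}

We next compare the two series \eqref{series}. Fix $n\ge2$, and write $s=s_n$ and $r=t-2s$. View $\Sigma_s$ as a piecewise constant function on $\R^d$. The kernel of the lattice convolution $p_r*\Sigma_s$ differs from $(p^0_r*\Sigma_s)(x-y)$ by a kernel with profile at most $e_\e*|\Sigma_s|$. This error tends to zero by Lemma \ref{heat}. The function $\Sigma_s-\tilde\Sigma_s$ is even almost everywhere, has integral zero, and is bounded in absolute value by the profile of the corresponding kernel. By \eqref{gain} for $p^0$ and \eqref{c2}, the difference of the $n$th terms has upper limit at most
$$C2^{n(1-\kappa)}s_n^{b+2\gamma}\le C2^{-n\gamma/2}t^{b+2\gamma}.$$
For $n=1$ this is immediate from \eqref{c2}. Both series converge uniformly along the sequences, so
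\begin{equation}\label{c3}
q_t-\tilde q_t=O(t^{b+2\gamma}).
\end{equation}

Iterating the first part of \eqref{c2} up to a fixed small time, at which $\varphi$ is bounded, gives
$$\limsup|\varphi_t|\le Ct+C\sum_{l\ge0:\ 2^lt\le1}2^{-l}(2^lt)^{b+2\gamma}\le Ct^{1\wedge(b+\gamma)} .$$
Together with \eqref{c1} and \eqref{c3}, this proves $(P_{1\wedge(b+\gamma)})$. After finitely many repetitions we obtain $(P_1)$. Hence \eqref{c1}--\eqref{c3} hold with $b=1$.

Pass to a subsequence along which $\varphi_h$ converges for every small dyadic $h=2^{-n}$. By \eqref{c2}, there is $\sigma\in\R$ such that
\begin{equation}\label{rate}
\varphi_h-\sigma h=O(h^{1+2\gamma}),\qquad h=2^{-n}.
\end{equation}
When \eqref{rate} holds, we say that the pair has \emph{relative rate} $\sigma$. By \eqref{shift}, adding numbers tending to $\theta$ and $\tilde\theta$ to the two growth rates changes $\sigma$ into $\sigma+\theta-\tilde\theta$. If $\sigma=0$, then \eqref{c3} gives
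\begin{equation}\label{c4}
\tau_h-\tilde\tau_h=O(h^{1+2\gamma}),\qquad h=2^{-n}.
\end{equation}

\medskip
\noindent{\bf Step 2.} \emph{One time step.} Let $\mu,\nu$ be independent regular sequences, and put $\rho(h)=\limsup[\tau_h-\tilde\tau_h]_h$. We claim that, for small $h$,
\begin{equation}\label{onestep}
\limsup\E\big|H_h(\mu,\nu)-\tilde H_h(\mu,\nu)\big|\le C\rho(h)+Ch^{1+\gamma}.
\end{equation}

For a random function $F$ on $\R^{nd}$, put $\tn F=\|\E[F\otimes F]\|_2^{1/2}$. This is the Schatten $4$-norm of the operator $\zeta\mapsto\E[\zeta F]$ from $L^2(\Omega)$ to $L^2(\R^{nd})$. It is therefore a norm, conditional expectation does not increase it, and $\tn{UF}\le\|U\|\,\tn F$. Directly from the definition, $|F|\le G$ implies $\tn F\le\tn G$. For independent $F$ and $G$, the Cauchy--Schwarz inequality gives $\E\la F,G\ra^2\le\tn F^2\tn G^2$.

Start both models from $\mu$, and let $M^n_t=\E[X_t^{\otimes n}\mid\mu]$. Lemma \ref{regular} bounds $\tn{\mu^{\otimes n}}$, $\tn{M^n_t}$ and $\tn{\tilde M^n_t}$. Put $d_n(t)=\limsup\tn{M^n_t-\tilde M^n_t}$. Apply \eqref{e1} and \eqref{e2} to both models, with $K\gamma\ge2$. By $(P_1)$, \eqref{c1} and Lemma \ref{vertex},
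$$d_n(t)\le C\rho(t)+Ct^{1+\gamma}+C\sum_{l\le n+K}\int_0^t(t-s)^{\gamma-1}d_l(s)\,ds .$$
Each $d_l$ is bounded, and $\rho(t)\le Ct$. Finitely many substitutions give $d_n(t)\le C_nt$ for every $n$. One more gives
\begin{equation}\label{dn}
d_n(h)\le C_n\rho(h)+C_nh^{1+\gamma}.
\end{equation}

Let $Z=\la X_h,\nu\ra$ and $z=\la p^0_h\mu,\nu\ra$. Both are nonnegative. Taylor's formula at $z$ gives
$$\Big|e^{-Z}-\sum_{n<N}a_n(z)Z^n\Big|\le|Z-z|^N,$$
where each $a_n(z)$ is $e^{-z}$ times a polynomial, and hence is bounded on $[0,\infty)$. The same holds for the second model, with the same $z$. Since $\E[Z^n\mid\mu,\nu]=\la M^n_h,\nu^{\otimes n}\ra$, the left side of \eqref{onestep} is at most
$$C\sum_{1\le n<N}d_n(h)+Ch^{N\gamma/2}$$
by \eqref{small}. Taking $N\gamma\ge4$ and using \eqref{dn} proves the claim.

\medskip
\noindent{\bf Step 3.} \emph{Convergence of the Laplace functionals.} Suppose that the relative rate is zero. Let $u,v\in L^1_+\cap L^2$. Let $X$ be the first model started from $u$, and let $Y$ be an independent copy of the second model started from $v$. We test $X$ against the backward solution of the second model by putting
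$$\Phi(s,r)=\E e^{-\la X_s,Y_r\ra}=\E\tilde H_r(X_s,v).$$
The Markov property and \eqref{dual} give
$$\Phi(s+h,r)-\Phi(s,r+h)=\E\big[H_h(X_s,Y_r)-\tilde H_h(X_s,Y_r)\big].$$
The functions $X_s$ and $Y_r$ are independent and regular. Divide $[0,t]$ into steps of dyadic length $h$ and at most one shorter step. By \eqref{onestep} and \eqref{c4}, with $(P_1)$ for the last step,
$$\limsup|\Phi(t,0)-\Phi(0,t)|\le C\big(h^{-1}h^{1+\gamma}+h\big).$$
The right side tends to zero with $h$. Furthermore,
\begin{equation}\label{lip}
|H_t(u,v)-H_t(u,v')|\le\chi_t\|u\|_2\|v-v'\|_2,
\end{equation}
and $\pi u\to u$, $\tilde\pi v\to v$ in $L^2$. Therefore
\begin{equation}\label{equiv}
H_t(u,v)-\tilde H_t(u,v)\longrightarrow0\qquad\text{for all }t,u,v .
\end{equation}

Conversely, \eqref{equiv} implies $\chi_t-\tilde\chi_t\to0$ for every $t$. Indeed, \eqref{e1}, \eqref{e2} and \eqref{tuned} give, uniformly along the sequences,
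$$1-H_t(au,av)=a^2\la\tau_tu,v\ra+O(a^3)\qquad(a\downarrow0).$$
Hence $\la(\tau_t-\tilde\tau_t)u,v\ra\to0$. Take for $v$ the indicator of a large ball; the tails are uniformly small because $[\tau_t]_t$ is bounded.

Now let both sequences have the same $J$ and the growth rates $\beta^*$ of Lemma \ref{tuning}. Suppose that a subsequence has relative rate $\sigma<0$. Adding $\sigma$ to the second growth rate gives relative rate zero. For the shifted model, $\tilde\chi_{t_0}$ then tends to $1$, contrary to Lemma \ref{tuning}(ii). The case $\sigma>0$ is symmetric.

Thus every subsequence has a further subsequence with relative rate zero. This remains true after adding to both growth rates numbers that tend to the same $\theta$. By \eqref{equiv}, under the assumption of part (i), $H_t(u,v)$ converges as $\e\to0$. Its limit $H^\theta_t(u,v)$ depends on $(\beta_\e)$ only through $\theta$.

\medskip
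\noindent{\bf Step 4.} \emph{Tightness.} Fix a bounded time interval and $X_0=\pi u$. We first show that, for every $N$,
\begin{equation}\label{energy}
\big\|\,\|\tau_sX_t\|_2^2\,\big\|_{L^N}\le C_Ns^{\gamma-1}.
\end{equation}
With $f=\tau_s*\tau_s$, we have $\|\tau_sX_t\|_2^2=\la X_t,fX_t\ra$ and $\|f\|_2\le Cs^{\gamma-1}$. H\"older's inequality gives
$$\E\la X_t,fX_t\ra^N\le\big(\E\la X_t,1\ra^{2N-1}\big)^{1/2}\big(\E\la X_t,(fX_t)^{2N}\ra\big)^{1/2}.$$
The last expectation is at most $\|f\|_2^{2N}\int\|\E[X_t(x)X_t^{\otimes2N}]\|_2\,dx$. Lemma \ref{regular}(i) now proves \eqref{energy}.

Let $\phi$ be a constant plus a function $\phi_0\in C_c^\infty$. Then $\|A\pi\phi\|_\infty\le C\int|\xi|^\alpha|\hat\phi_0|$. Write
$$\la X_{t+h}-X_t,\phi\ra=\la X_{t+h}-m_h^{X_t},\phi\ra+\la m_h^{X_t}-\tau_hX_t,\phi\ra+\la X_t,\tau_h\phi-\pi\phi\ra .$$
By \eqref{bracket2}, the first term is a martingale increment with bracket at most $C\|\phi\|_\infty^2\int_t^{t+h}\la X_s,1\ra ds$. By \eqref{e1} and \eqref{e2}, the second is bounded by $C\|\phi\|_\infty\int_0^h\|\tau_sX_t\|_2^2ds$. By \eqref{tuned}, the third is bounded by $Ch^{2\gamma}\la X_t,1\ra$. Hence
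\begin{equation}\label{holder}
\|\la X_{t+h}-X_t,\phi\ra\|_{L^N}\le C_Nh^\gamma .
\end{equation}
Kolmogorov's criterion applies for large $N$. These functions $\phi$ are dense among continuous functions on the one-point compactification of $\R^d$. The processes are therefore tight as continuous paths of finite measures on that compactification.

It remains to exclude mass at infinity, for which we use cut-offs as in \cite{JMW}. Let $f_n=1-\psi(\cdot/n)$, where $\psi\in C_c^\infty$ is radially nonincreasing and equals $1$ near the origin. The constant in \eqref{holder} is uniform over $\phi=f_n$. Moreover, $\E\la X_t,f_n\ra\le\la\tau_tu,f_n\ra$ tends to zero as $n\to\infty$, uniformly in $\e$. For any limit point, $\la X_t,f_n\ra$ decreases to $X_t(\{\infty\})$, which therefore vanishes almost surely for each $t$.

Kolmogorov's theorem bounds the expected H\"older norms of $t\mapsto\la X_t,f_n\ra$ uniformly in $n$. By Fatou's lemma, $t\mapsto X_t(\{\infty\})$ is almost surely continuous. It is thus identically zero, and tightness holds in $C([0,\infty),M_F)$.

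\medskip
\noindent{\bf Step 5.} \emph{Identification of the limit.} Fix $s\ge0$, $t>0$ and $0\le v\in C_c$. Let $Y$ be an independent copy of the lattice model started from $v$. By \eqref{dual},
$$H_t(\mu,v)=\E H_h(\mu,Y_{t-h}),\qquad H_{t-h}(p^0_h\mu,v)=\E e^{-\la p^0_h\mu,Y_{t-h}\ra}.$$
Hence \eqref{small} gives
$$\limsup_{\e\to0}\E\big|H_t(X_s,v)-H_{t-h}(p^0_hX_s,v)\big|\le Ch^{\gamma/2}.$$
If $\mu_\e\to\mu$ in $M_F$, then $p^0_h\mu_\e\to p^0_h\mu$ in $L^1\cap L^2$. Step 3 and \eqref{lip} give $H_{t-h}(p^0_h\mu_\e,v)\to H^\theta_{t-h}(p^0_h\mu,v)$. Testing against bounded continuous functionals of the past, we find that every limit point satisfies
$$\E\Big|\E\big[e^{-\la X_{s+t},v\ra}\mid X_r,\,r\le s\big]-H^\theta_{t-h}(p^0_hX_s,v)\Big|\le Ch^{\gamma/2}.$$
Along $h=2^{-n}$ the convergence is almost sure. The conditional law of $X_{s+t}$ given the past is therefore a function of $X_s$, and this function is determined by $t$ and $H^\theta$. Since $X_0=u$, all finite-dimensional distributions are determined. This proves (i).

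For (ii), the sequences $\beta^*_\e+\theta$ and $\beta^*_\e+\theta'$ have relative rate $\theta-\theta'$. If their limits agree, the converse in Step 3 forces this rate to vanish. For two different jump rates, choose a subsequence along which $\beta^*_\e$ and $\tilde\beta^*_\e$ have a relative rate $\sigma$. Step 3 gives $H^\theta=\tilde H^{\theta+\sigma}$ for all $\theta$, so the laws agree.

\medskip
\noindent{\bf Step 6.} \emph{Size of the renormalization.} Let $d>\alpha$ and $\beta=\beta^*_\e$. By \eqref{crude}, $t^{-1}\log\chi_t\to\beta^*_\e$ as $t\to0$. Since $\chi_{t_0}=1$, telescoping gives
$$\beta^*_\e=\sum_{s=2^{-n}t_0,\ n\ge1}\frac{2\log\chi_s-\log\chi_{2s}}{2s}\asymp\sum_s\frac{\|\Gamma_{s,s}\|_1}{s}.$$
For $s\ge\e^\alpha$ we use $\|\Gamma_{s,s}\|_1\le Cs^{2\gamma}$. For smaller $s$, the bound $\|\tau_r\|_2\le C\e^{-d/2}$ and \eqref{v1} give $\|\Gamma_{s,s}\|_1\le Cs^2\e^{-d}$. As $\alpha(2\gamma-1)=\alpha-d$, the sum is at most $C\e^{\alpha-d}$.

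For the lower bound, use \eqref{e3} with $K=2$, \eqref{e2} with $K=1$, and \eqref{tuned}. They give, uniformly in $\e$,
$$\|\Gamma_{s,s}\|_1=2g^2\int_0^s\!\!\int_0^s\|p_{r+r'}\|_2^2\,dr\,dr'+O(s^{3\gamma}).$$
Plancherel's formula gives $\|p_r\|_2^2\ge cr^{-d/\alpha}$ for $r\ge\e^\alpha$. The single term with $s\in[\e^\alpha,2\e^\alpha)$ is therefore at least $c\e^{\alpha-d}$ for small $\e$. This proves (iii).\hfill$\square$

\paragraph{Proof of Theorem \ref{props}}
Self-duality passes to the limit in \eqref{dual}. First and second moments converge by Lemma \ref{regular}(i). It is thus enough to prove \eqref{noise} and \eqref{comp} on the lattice, letting $\e\to0$ and then $h\to0$. In this double limit, \eqref{e1} and \eqref{tuned} show that $m^u_s$ and $\tau_su$ tend to $u$ in $L^2$, uniformly for $s\le h$, and remain bounded in $L^\infty$. The same holds for $v$.

By \eqref{bracket2}, with $G_s=\int v(y)D^{X_s}_{h-s}(y,\cdot)\,dy$,
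$${\rm Var}^u\la X_h,v\ra=2g\int_0^h\E^u\la X_s,G_s^2\ra\,ds .$$
By \eqref{taylor},
$$0\le\la X_s,(\tau_{h-s}v)^2-G_s^2\ra\le C\la T^2_{h-s}X_s^{\otimes2},v\ra ,$$
and the right side has expectation at most $Ch^\gamma$. Since $\la m^u_s,(\tau_{h-s}v)^2\ra\to\la u,v^2\ra$, we obtain \eqref{noise}.

By \eqref{mdual} and \eqref{bracket},
\begin{align*}
\la2m^u_h-m^{2u}_h,v\ra&=\lim_{a\downarrow0}a^{-1}\E^{av}\big(1-e^{-\la X_h,u\ra}\big)^2\\
&=2g\lim_{a\downarrow0}a^{-1}\int_0^h\E^{av}\big\la X_s,(w_{h-s}^{X_s,u})^2\big\ra\,ds ,
\end{align*}
because the square of the mean of $1-e^{-\la X_h,u\ra}$ is $O(a^2)$. The inequalities $1-z\le e^{-z}\le1$ give
$$0\le\big\la\mu,(m^u_r)^2-(w_r^{\mu,u})^2\big\ra\le C\big\la\mu^{\otimes2},\E^uX_r^{\otimes2}\big\ra .$$
By \eqref{e2} and \eqref{tuned}, $\limsup_{a\downarrow0}a^{-1}\|\E^{av}X_s^{\otimes2}\|_2\le Cs^\gamma$. Hence
$$\la2m^u_h-m^{2u}_h,v\ra=2g\int_0^h\la\tau_sv,(m^u_{h-s})^2\ra\,ds+O(h^{1+\gamma}),$$
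which proves \eqref{comp}.\hfill$\square$

\section{Concluding remarks}

For every $d<2\alpha$, logistic populations with stable dispersal have a universal continuum limit with pointwise competition, and the growth rate is the only parameter that needs renormalization. The condition $d<2\alpha$ enters through the integrability of $\|p_t\|_2$ at $t=0$. The exponent in Step 1 improves by $\gamma$ at each repetition, so the argument takes more steps near the upper critical dimension but is otherwise unchanged.

Some questions are left open. We obtain the process as a unique scaling limit and do not characterize it by a martingale problem. Our proof uses exact self-duality, so it does not cover the model of \cite{JMW} in continuous space with a shrinking competition kernel, although we expect the same limit. We prove nothing for $d\ge2\alpha$. Finally, the predictions of \cite{JOWH,HH} on the extinction transition and its critical exponents can now be posed as questions about the laws $P^u_\theta$.

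\end{document}
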